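\documentclass[11pt]{article}
\usepackage{fullpage,times,amsmath,amssymb,amsthm}
\usepackage[ruled,vlined]{algorithm2e}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{example}{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\alg}{\mathcal A}
\newcommand{\pc}{\mathcal P}
\newcommand{\eps}{\epsilon}
\newcommand{\OPT}{\mathrm{OPT}}

\begin{document}
\title{Budget-Balanced Cost Sharing from Arbitrary Approximation Algorithms}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A cost-sharing mechanism should be truthful, should charge the agents it serves roughly what it costs to serve them, and should approximately minimize social cost. For the Steiner tree problem with $n$ agents, the best known polynomial-time mechanisms of this kind are $2$-budget-balanced and $O(\log^2 n)$-approximate. Both bounds are optimal for Moulin mechanisms, and it has been open whether either can be improved in polynomial time without giving up the other.

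We improve both at once, by a black-box reduction that applies to every subadditive cost-sharing problem. Given any $\alpha$-approximation algorithm for the cost of serving a set, and any $\rho$-approximation algorithm for the prize-collecting version, we construct a deterministic, weakly group-strategyproof, polynomial-time mechanism that is $(1+\eps)\alpha$-budget-balanced and $O((\rho+\alpha/\eps^2)\log n)$-approximate. This gives an $O(\log n)$ approximation with budget balance $1.39$ for Steiner tree, less than $2$ for Steiner forest, $1+\eps$ for planar Steiner forest, and $1.49$ for metric facility location. The factor $\log n$ is necessary, and no polynomial-time mechanism with bounded approximation factor has budget balance better than the approximability of the underlying problem.
\end{abstract}

\section{Introduction}

Suppose that $n$ towns would like to be connected to a power station. Each town privately knows what a connection is worth to it. A public utility must choose a set $S$ of towns, build a network that reaches them, and divide the bill. The utility may not run a deficit. It also may not collect much more than the cost $C(S)$ of the cheapest network for $S$. Subject to this, it wants to minimize the \emph{social cost}, which is the cost of the network plus the values of the towns left out. How well can it do, if the towns bid strategically and the cheapest network is NP-hard to find?

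The standard tool is the Moulin mechanism \cite{Mou99,MS01}. Jain and Vazirani \cite{JV01} used it to solve this Steiner tree problem with revenue at most $2C(S)$, and Roughgarden and Sundararajan \cite{RS09} showed that their mechanism approximates social cost within $O(\log^2 n)$. The tool can do no more. No Moulin mechanism has budget balance better than $2$ \cite{KLSZ08}, and none with constant budget balance is $o(\log^2 n)$-approximate \cite{RS09}. Yet Steiner trees can be approximated within $1.39$ \cite{BGRS13}, and the lower bound on social cost for general truthful mechanisms is only $\Omega(\log n)$ \cite{DMRS08}.

Better mechanisms are known once a requirement is dropped. With exponential time, exact budget balance is compatible with an $O(\log n)$ approximation \cite{BMS07}. If social cost is ignored, budget balance can match the ratio of an approximation algorithm \cite{BS08}. If overcharging is allowed, an $O(\log n)$ approximation is possible in polynomial time \cite{GS12}. This leaves two questions, which go back to the work of Mehta, Roughgarden and Sundararajan \cite{MRS09} on acyclic mechanisms. Can a truthful polynomial-time Steiner tree mechanism with constant budget balance be $o(\log^2 n)$-approximate? And can a truthful polynomial-time mechanism with polylogarithmic approximation factor have budget balance as good as the best approximation algorithms: below $2$ for Steiner tree, or below $1.61$ for metric facility location?

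\paragraph{Our Results}
One reduction answers both questions affirmatively. It applies whenever solutions for two sets of agents can be combined at no more than the sum of their costs. It takes an $\alpha$-approximation algorithm for serving a given set and a $\rho$-approximation algorithm for social cost, with no incentive or monotonicity requirement on either. It returns an ascending-price mechanism that is $(1+\eps)\alpha$-budget-balanced and $O((\rho+\alpha/\eps^2)\log n)$-approximate (Theorem~\ref{thm:main}). Note that $\rho$ does not affect budget balance. Table~\ref{tab} lists some consequences. Section~\ref{sec:lb} shows that the factors $\alpha$ and $\log n$ are necessary, and that the assumption on costs cannot be dropped.

\begin{table}[t]
\centering
\begin{tabular}{l|cc|cc}
 & \multicolumn{2}{c|}{Earlier work} & \multicolumn{2}{c}{This paper}\\
Problem & Balance & Social cost & Balance & Social cost\\ \hline
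Steiner tree \cite{JV01,RS09} & $2$ & $O(\log^2 n)$ & $\ln 4+\eps$ & $O(\log n)$\\
Steiner forest \cite{KLSZ08,CRS06} & $2$ & $O(\log^2 n)$ & below $2$ & $O(\log n)$\\
Planar Steiner forest \cite{KLSZ08,CRS06} & $2$ & $O(\log^2 n)$ & $1+\eps$ & $O(\log n)$\\
Metric facility location \cite{MRS09} & $1.61$ & $O(\log n)$ & $1.488+\eps$ & $O(\log n)$
\end{tabular}
\caption{Truthful polynomial-time mechanisms, for constant $\eps>0$.}
\label{tab}
\end{table}

The starting point is an idea of Fu, Lucier, Sivan and Syrgkanis \cite{FLSS13}. They truncate the output of an algorithm at geometrically increasing price thresholds. A threshold that fails to pay for the output raises less revenue than the algorithm's own cost, so doubling it excludes little value. We apply this argument to a shrinking pool of agents, and set aside each group that pays for itself.

Thresholds recover costs, but they can overcharge by an arbitrary factor. Take two agents with additive costs $\delta$ and $1$, and values $1$ and $0.4$. A common threshold climbs past $0.4$, the second agent leaves, and the first pays more than $0.4$ for a service that costs $\delta$. Refunds would in general destroy truthfulness, and an approximation algorithm cannot tell us beforehand which subsets of agents are about to be overcharged.

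We therefore protect the mechanism against a collapse in cost. At scale $B$, we admit only agents who can be served alone at cost at most $B$. Among them we choose a \emph{ballast}, a set of cost about $B/\eps$, and make no offers to it while the thresholds rise. With the ballast present, one acceptance or departure changes the revenue or the optimal cost by a relatively small amount, so we can stop when revenue first meets cost. If that never happens, the amount left unpaid is only $O(B/\eps)$. We collect it from the agents in an order that keeps a smaller ballast in place at every step.

\paragraph{Related work}
Roughgarden and Sundararajan \cite{RS09} introduced social cost as a measure for cost-sharing mechanisms. The Moulin mechanisms of \cite{JV01,KLSZ08} are group-strategyproof. Devanur, Mihail and Vazirani \cite{DMV05} obtained better budget balance for set cover and facility location by relaxing this property. Mehta et al.\ \cite{MRS09} generalized their mechanisms to the acyclic ones, which are weakly group-strategyproof. Our mechanism has the same incentive guarantee, but it is not acyclic in their technical sense, because its prices depend on when agents left. So we do not settle the two questions within that subclass. To our knowledge, both were open even for mechanisms that are merely truthful.

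Bleischwitz, Monien and Schoppmann \cite{BMS07} obtain exact budget balance and an $O(\log n)$ approximation for all subadditive costs. They repeatedly serve a most cost-efficient group, which is NP-hard to find for Steiner tree. Setting aside groups that pay for themselves follows their work and \cite{DMV05}. Running an approximation algorithm on the prefixes of a list of agents follows Brenner and Sch\"afer \cite{BS08}, whose mechanisms can lose a factor linear in $n$ in social cost.

The closest reductions are those of Georgiou and Swamy \cite{GS12} and Fu et al.\ \cite{FLSS13}. The former turns a truthful, no-bossy algorithm into a cost-recovering mechanism at a loss of $O(\log n)$. The latter handles arbitrary algorithms in the Bayesian setting, and also bounds the loss in terms of the range of the values. Neither guarantees revenue within a constant factor of the cost.

\section{Preliminaries}

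\paragraph{Subadditive Cost-Sharing Problems}
Every set $S\subseteq[n]$ of agents has a nonempty family of \emph{solutions} with nonnegative costs, and $C(S)$ is the least such cost. The problem is \emph{subadditive} if the following hold.
\begin{enumerate}
\item The empty set has a solution of cost $0$.
\item A solution for a set is also a solution for each of its subsets.
\item Solutions for $S$ and $T$ can be combined in polynomial time into a solution for $S\cup T$ that costs at most the sum of their costs.
\end{enumerate}
Thus $C$ is monotone and subadditive. For a vector $x$ we write $x(S)=\sum_{i\in S}x_i$. The symbol $\log$ denotes the base-$2$ logarithm, and $H_n=\sum_{j=1}^n1/j$.

\paragraph{Budget Balance and Social Cost}
Agent $i$ has a private value $v_i\ge0$ and submits a bid $b_i\ge 0$. A mechanism outputs a set $S$, a solution for $S$ of some cost $\gamma$, and payments $p_i\in[0,b_i]$ for $i\in S$. A served agent has utility $v_i-p_i$. The others pay nothing and have utility $0$. The mechanism is \emph{weakly group-strategyproof} if, whatever the other agents bid, no coalition has a misreport that makes every member strictly better off. Coalitions of size one give truthfulness.

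The mechanism is \emph{$\beta$-budget-balanced} if, for all bids,
\[
\gamma\le p(S)\le\beta\, C(S).
\]
The upper bound refers to the \emph{optimal} cost of serving $S$. The mechanism is \emph{$r$-approximate} if, under truthful bids, its social cost $\gamma+v([n]\setminus S)$ is at most $r\cdot\OPT$, where
\[
\OPT=\min_{O\subseteq[n]}\big(C(O)+v([n]\setminus O)\big).
\]
Some papers instead require $\gamma/\beta\le p(S)\le C(S)$. To meet that convention, multiply the bids by $\beta$ and divide the payments by $\beta$. The approximation factor grows by at most a factor of $\beta$.

\paragraph{Black-Box Access}
We are given two deterministic algorithms; see Remark~\ref{rem:random} for randomization.
\begin{itemize}
\item On input $X$, algorithm $\alg$ returns a solution for $X$ of cost $a(X)\le\alpha C(X)$, where $\alpha\ge1$.
\item On input a set $R$ and a penalty $q$, algorithm $\pc$ returns a set $T\subseteq R$ and a solution for $T$ whose cost $k$ satisfies
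\begin{equation}\label{eq:pc}
k+q|R\setminus T|\le\rho\min_{X\subseteq R}\big(C(X)+q|R\setminus X|\big).
\end{equation}
\end{itemize}
The second task is the prize-collecting problem with uniform penalties. Equivalently, it is social cost minimization when all values are $0$ or $q$.

Let $s_i=a(\{i\})$. Put $c(\emptyset)=0$, and for $X\neq\emptyset$ put
\[
c(X)=\min\Big\{a(X),\ s(X),\ \min_{i\in X}\big(a(X\setminus\{i\})+s_i\big)\Big\}.
\]
With $O(n)$ calls to $\alg$ we can compute $c(X)$ and a solution for $X$ of cost at most $c(X)$. Moreover,
\begin{equation}\label{eq:c}
c(X)\le\alpha C(X)\qquad\text{and}\qquad c(X)\le\alpha C(X\setminus\{i\})+s_i\quad\text{for all }i\in X.
\end{equation}

\paragraph{Ascending Mechanisms}
An \emph{ascending mechanism} keeps a price $p_i$ for each agent, initially $0$, and reads the bids only through \emph{offers}. An offer $q\le p_i$ to agent $i$ has no effect. An offer $q>p_i$ is accepted if $b_i\ge q$, and then $p_i$ becomes $q$. Otherwise it is refused, and $i$ is \emph{removed} for good. Removed agents are never served, and served agents pay their final prices. The following fact is standard; Appendix~\ref{app} includes a proof.

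\begin{lemma}[see \cite{MS20}]\label{lem:wgsp}
Every ascending mechanism is weakly group-strategyproof.
\end{lemma}

\section{Budget-Balanced Cost Recovery}\label{sec:main}

This section proves the main theorem.

\begin{theorem}\label{thm:main}
Given a subadditive cost-sharing problem, black-box access to $\alg$ and $\pc$, and a rational $\eps\in(0,1]$, Algorithm~\ref{alg:main} is a deterministic, weakly group-strategyproof, polynomial-time mechanism. It is $(1+\eps)\alpha$-budget-balanced, and its social cost is at most
\[
77\,\max\{\rho,\ \alpha/\eps^2\}\,\log(2n)\cdot\OPT .
\]
\end{theorem}

The mechanism maintains a set $S$ of \emph{committed} agents, who will be served and receive no more offers, and an ordered \emph{waiting list} $W=(w_1,\dots,w_m)$. Every other agent has either been removed or not yet been admitted. To \emph{commit} agents is to move them from $W$ to $S$. An agent who refuses an offer is deleted from the current waiting list and from the pool that was receiving offers. The \emph{prefixes} of the state are the sets
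\[
X_t=S\cup\{w_1,\dots,w_t\},\qquad 0\le t\le m.
\]

\begin{definition}
A set $X$ is \emph{funded} if the mechanism holds a solution for $X$ of cost at most $p(X)$. It is \emph{fair} if $p(X)\le(1+\eps)\alpha C(X)$. The state is \emph{safe} if $S$ is funded and all of $X_0,\dots,X_m$ are fair.
\end{definition}

A set with $p(X)\ge c(X)$ is funded, and by \eqref{eq:c} a set with $p(X)<c(X)$ is fair. Safety will give budget balance. To bound social cost, we let $\pi_i$ be the highest price offered to $i$ so far (initially $0$), and we track $\Pi=\sum_i\pi_i$. Every agent who has not been removed has $\pi_i=p_i$.

The mechanism runs in phases. Each phase has a scale $B>0$, and we write
\[
K=B/\eps,\qquad M=B/\eps^2,\qquad J=\lceil\log n\rceil .
\]
Since $B=\eps K$,
\begin{equation}\label{eq:heavy}
p(X)\le\alpha C(X)+B\ \text{ and }\ \alpha C(X)\ge K\quad\Longrightarrow\quad X\text{ is fair.}
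\end{equation}
A phase consists of two procedures, which we analyze in turn.

\subsection{Screening at Geometric Thresholds}

Algorithm~\ref{alg:screen} sets aside a ballast $Z$ and raises a threshold on the remaining pool $R$. Groups that pay for themselves move from $R$ to a set $F$. Agents in $Z$, $R$ and $F$ keep their places in $W$ until they are committed or removed. The procedure gives up, or \emph{overflows}, when it finds that the scale is too small.

\begin{algorithm}[t]
\SetKwInOut{Input}{Input}
\Input{A scale $B$, and a safe state with $W\neq\emptyset$ and $s_i\le B$ for all $i\in W$}
\BlankLine
\nl Let $Z$ be the shortest initial segment of $W$ with $c(Z)\ge K$, or $Z=W$ if there is none. Set $R=W\setminus Z$ and $F=\emptyset$\;
\nl \emph{Stopping rule, applied now and after every single offer in step 3:} if $p(S\cup W)\ge c(S\cup W)$, commit all of $W$ and return\;
\nl \For{$j=0$ \KwTo $J$}{
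 Set $q=2^{j-J}B$, and offer $q$ to the agents of $R$, one at a time\;
 \eIf{$j=J$}{Move all of $R$ to $F$\;}{
  Run $\pc(R,q)$ to get a set $T$ and a solution of cost $k$\;
  If $k\le q|T|$, move $T$ from $R$ to $F$\;
  If now $q|R|>M$, declare \emph{overflow} and go to step 5\;
 }
}
\nl If $p(F)\ge K+B$, commit $F$\;
\nl In the current state, let $t$ be the largest index with $p(X_t)\ge c(X_t)$, or $0$ if there is none. Commit $w_1,\dots,w_t$\;
\caption{\textsc{Screen}$(B)$}
\label{alg:screen}
\end{algorithm}

\begin{lemma}\label{lem:screen}
On the stated input, Algorithm~\ref{alg:screen} has the following properties.
\begin{enumerate}
\item[(a)] If the bids are truthful and $M\ge\rho\,\OPT$, it does not overflow.
\item[(b)] It increases $\Pi$ by at most $B+2JM$.
\item[(c)] Unless it overflows, it ends holding a solution for $W$ of cost at most $2(K+B)$.
\item[(d)] It ends in a safe state.
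\end{enumerate}
\end{lemma}

\begin{proof}
Parts (a) and (b) adapt the threshold argument of \cite{FLSS13}.

(a) Let $O$ attain $\OPT$. When $\pc(R,q)$ is called, every agent in $R$ has value at least $q$. Taking $X=O\cap R$ in \eqref{eq:pc} gives
\[
k+q|R\setminus T|\le\rho\big(C(O)+v(R\setminus O)\big)\le\rho\,\OPT\le M .
\]
If $T$ is moved, the new pool is $R\setminus T$, and $q|R\setminus T|\le M$. If $T$ is not moved, then $q|T|<k$, so $q|R|<k+q|R\setminus T|\le M$.

(b) Iteration $0$ makes at most $n$ offers, each at most $B/n$. An iteration $j\ge1$ with threshold $q$ is reached only if the previous one ended with $(q/2)|R|\le M$. Its offers therefore total at most $2M$.

(c) If the stopping rule fires, $W$ ends empty. Suppose that it does not. Without its last agent, $Z$ has a solution of cost less than $K$. So we hold a solution for $Z$ of cost at most $K+B$.

Next, $F$ is funded. It is a disjoint union of sets $T$ with solutions of cost $k\le q|T|\le p(T)$, and of single agents with $s_i\le B\le p_i$. None of these agents receives an offer in this procedure after entering $F$.

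Without overflow, step 4 is reached with $W=Z\cup F$. Either $F$ is committed there, or its solution costs at most $p(F)<K+B$. Step 5 only shrinks $W$.

(d) The agents of $Z$ receive no offers. Also, if $R$ is initially nonempty, then
\begin{equation}\label{eq:ballast}
\alpha C(X)\ge\alpha C(Z)\ge c(Z)\ge K\qquad\text{for all }X\supseteq Z.
\end{equation}

Suppose first that the stopping rule fires. The new committed set is funded, and it is the only prefix, so we need only show that it is fair. If no offer has been made, it is a prefix of the initial safe state. Otherwise, let $X$ be the set $S\cup W$ just before the last offer, and let $i$ be the recipient. At that time $p(X)<c(X)$. If $i$ accepted, the total price rose by at most $B$, so now $p(X)\le\alpha C(X)+B$. If $i$ refused, then by \eqref{eq:c},
\[
p(X\setminus\{i\})<c(X)\le\alpha C(X\setminus\{i\})+B .
\]
In both cases the new committed set contains $Z$, so it is fair by \eqref{eq:heavy} and \eqref{eq:ballast}.

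Suppose now that the rule never fires, and consider the state just before step 5, with or without overflow. The set $X_0=S$ is funded, since it is either the initial committed set or the disjoint union of that set and $F$. The list $W$ still contains $Z$, so $m\ge1$. The last test of the stopping rule failed, so $p(X_m)<c(X_m)$. Hence the index $t$ of step 5 satisfies $t<m$.

By the choice of $t$, the set $X_t$ is funded. Every longer prefix $X$ has $p(X)<c(X)$ and is therefore fair. It remains to show that $X_t$ is fair. By \eqref{eq:c},
\begin{equation}\label{eq:near}
p(X_t)\le p(X_{t+1})<c(X_{t+1})\le\alpha C(X_t)+B .
\end{equation}
There are three cases.
\begin{itemize}
\item If $F$ was committed in step 4, then $p(X_t)\ge p(F)\ge K+B$. So \eqref{eq:near} gives $\alpha C(X_t)\ge K$, and \eqref{eq:heavy} applies.
\item If $F$ was not committed and $t\le|Z|$, then $X_t$ is a prefix of the initial state with unchanged prices, and so it is fair.
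\item If $F$ was not committed and $t>|Z|$, then $R$ was initially nonempty and $X_t\supseteq Z$. So \eqref{eq:heavy} applies by \eqref{eq:ballast} and \eqref{eq:near}.\qedhere
\end{itemize}
\end{proof}

\subsection{Settling a Cheap Waiting List}

If screening does not overflow, the agents still waiting can be served cheaply, but someone has to pay. Algorithm~\ref{alg:settle} finds the shortest prefix that accounts for almost all of the additional cost, and asks the agents behind it to share the deficit equally, as in the Shapley mechanism \cite{MS01}. This prefix now acts as the ballast: it keeps the revenue target fair no matter who else leaves. If everyone behind it leaves, its last agent is asked to pay. If that agent also leaves, the additional cost falls by a factor of $1+\eps$.

\begin{algorithm}[t]
\SetKwInOut{Input}{Input}
\Input{A safe state, and a solution for $W$ of cost at most $D$}
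\BlankLine
\nl Let $w_1,\dots,w_m$, $X_0,\dots,X_m$ and $p^0$ be the initial list, prefixes and prices. For $1\le t\le m$, set
$g_t=\min\{c(X_t),\,p^0(X_0)+D\}$ and $d_t=g_t-p^0(X_0)$. Then set $t=m$\;
\nl \While{$t>0$ and $p^0(X_t)<g_t$}{
 Let $r\ge1$ be the smallest index with $(1+\eps)d_r\ge d_t$\;
 \For{$Y=\{w_{r+1},\dots,w_t\}$, and then for $Y=\{w_r\}$}{
  \While{$Y\ne\emptyset$}{
   Set $y=\big(g_t-p^0(X_r\cup Y)\big)/|Y|$\;
   Offer $p^0_i+y$ to each $i\in Y$ in turn, stopping at the first refusal\;
   If nobody refused, commit all of $W$ and return. Otherwise the agent who refused leaves $Y$ and $W$\;
  }
 }
 Set $t=r-1$\;
}
\nl Commit all of $W$\;
\caption{\textsc{Settle}$(D)$}
\label{alg:settle}
\end{algorithm}

\begin{lemma}\label{lem:settle}
On the stated input, Algorithm~\ref{alg:settle} ends in a safe state with $W=\emptyset$. It increases $\Pi$ by at most $(1+1/\eps)(H_n+1)D$.
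\end{lemma}

\begin{proof}
For each $t\ge1$ we hold a solution for $X_t$ of cost at most $g_t$. It is either the one that comes with $c(X_t)$, or the combination of the solutions for $X_0$ and $W$.

Call an iteration of the outer loop a \emph{round}. Whenever the condition of that loop is tested, the waiting list is $(w_1,\dots,w_t)$, and these agents have their initial prices. If the condition fails, then $X_t$ is funded. It is fair because the initial state was safe. So step 3 ends in a safe state.

Now consider a round. We have $d_t>0$, because $g_t>p^0(X_t)\ge p^0(X_0)$. Hence $r$ exists and $r\le t$. Throughout the inner loop, $S\cup W=X_r\cup Y$, and this set lies between $X_0$ and $X_t$. It follows that
\begin{equation}\label{eq:y}
0<y\le d_t/|Y| .
\end{equation}
As $Y$ shrinks, the numerator of $y$ does not decrease, so $y$ increases. Therefore, if nobody refuses, every $i\in Y$ has price exactly $p^0_i+y$, and $p(X_r\cup Y)=g_t$. The set $X_r\cup Y$ is then funded by the solution for $X_t$. It is fair because
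\[
g_t\le p^0(X_0)+(1+\eps)d_r\le(1+\eps)g_r\le(1+\eps)c(X_r)\le(1+\eps)\alpha C(X_r\cup Y).
\]

It remains to bound the increase in $\Pi$. Consider the first set $Y$ of a round. By \eqref{eq:y}, an agent who leaves when $|Y|=\ell$ has had $\pi_i$ raised by at most $d_t/\ell$ in total. If $\ell$ agents survive, the same bound holds for each of them. So this set contributes at most $H_nd_t$, and $w_r$ contributes at most $d_t$ more.

If another round follows, its index is $r-1$, and $d_{r-1}<d_t/(1+\eps)$ by the choice of $r$. The first round has $d_m\le D$. The values $d_t$ over all rounds therefore sum to at most $(1+1/\eps)D$.
\end{proof}

\subsection{The Reduction}

The right scale depends on the private values, so Algorithm~\ref{alg:main} searches for it by doubling. It does not need to know $\alpha$ or $\rho$.

\begin{algorithm}[t]
\SetKwInOut{Input}{Input}\SetKwInOut{Output}{Output}
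\Input{Algorithms $\alg$ and $\pc$, a parameter $\eps$, and the bids}
\Output{The served set, a solution for it, and the payments}
\BlankLine
\nl Set $S=\{i:s_i=0\}$, $W=\emptyset$ and all prices to $0$. If $S=[n]$, go to step 3. Otherwise set $B=B_0$, the least positive $s_i$\;
\nl \While{some agent is neither committed nor removed}{
 Append to $W$ every agent with $0<s_i\le B$ who has not been admitted before\;
 \If{$W\neq\emptyset$}{
  Run \textsc{Screen}$(B)$\;
  If it did not overflow, run \textsc{Settle}$(2(K+B))$\;
 }
 Set $B=2B$\;
}
\nl Serve $S$ with the solution that funds it, and charge $p_i$ to each $i\in S$\;
\caption{A black-box reduction from budget-balanced cost sharing to approximation}
\label{alg:main}
\end{algorithm}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The mechanism is ascending, so it is weakly group-strategyproof by Lemma~\ref{lem:wgsp}.

\emph{Running time.} Once $B>s([n])$, no agent remains to be admitted, and $c(X)\le s(X)<K$ for all $X$. Then $Z=W$, screening cannot overflow, and the phase empties $W$. So there are at most $2+\log(s([n])/B_0)$ phases, which is polynomial in the input length. Each phase makes $O(n^2)$ offers and polynomially many oracle calls. All numbers have polynomial length. Indeed, between procedures the price of a waiting agent is $0$ or a threshold, and $p(S)$ is a sum of polynomially many thresholds, values of $c$ and values of $D$. Each surcharge $y$ is a difference of such sums divided by an integer at most $n$.

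\emph{Budget balance.} The initial state is safe, since the agents with $s_i=0$ have a joint solution of cost $0$. Appending agents of price $0$ preserves safety, because $C$ is monotone. By Lemma~\ref{lem:screen}(c,d) and Lemma~\ref{lem:settle}, each procedure receives a valid input and preserves safety. So the final set $S$ is funded and fair, which is $(1+\eps)\alpha$-budget balance.

\emph{Social cost.} Assume truthful bids, and let $O$ attain $\OPT$. A served agent pays $\pi_i\le v_i$, and an unserved agent has $v_i<\pi_i$. Since the payments cover the cost $\gamma$ of the solution,
\begin{equation}\label{eq:sc}
\gamma+v([n]\setminus S)\le\sum_{i=1}^n\min\{v_i,\pi_i\}\le v([n]\setminus O)+\pi(O)\le\OPT+\pi(O).
\end{equation}
If $s_i=0$ for all $i\in O$, then $\pi(O)=0$ and we are done. Otherwise let $\theta=\max\{\alpha,\eps^2\rho\}\,\OPT$. Every $i\in O$ has $s_i\le\alpha C(O)\le\theta$, and in particular $B_0\le\theta$. Let $B^*$ be the first of $B_0,2B_0,4B_0,\dots$ that is at least $\theta$. Then $B^*\le2\theta$.

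Suppose that the phase of scale $B^*$ is reached. After its admission step, no agent of $O$ remains to be admitted. The phase has $M\ge\rho\,\OPT$, so by Lemma~\ref{lem:screen}(a) it does not overflow, and it ends with $W=\emptyset$. Hence agents of $O$ receive offers only in phases of scale at most $B^*$.

Let $L=\log(2n)$, which is at least each of $1$, $J$ and $H_n$. We have $2(K+B)\le4B/\eps$ and $1+1/\eps\le2/\eps$. By Lemma~\ref{lem:screen}(b) and Lemma~\ref{lem:settle}, a phase of scale $B$ increases $\Pi$ by at most
\[
B+2JM+8(H_n+1)M\le 19LM=19LB/\eps^2 .
\]
The scales up to $B^*$ sum to at most $2B^*\le4\theta$. Therefore
\[
\pi(O)\le76L\theta/\eps^2=76L\max\{\rho,\alpha/\eps^2\}\,\OPT,
\]
and \eqref{eq:sc} completes the proof.
\end{proof}

\section{Applications of the Black-Box Reduction}

In \emph{Steiner tree}, an agent is a vertex to be connected to a root, and in \emph{Steiner forest} it is a pair of vertices to be connected to each other. In \emph{survivable network design}, the pair needs a publicly known number of edge-disjoint paths. In \emph{metric TSP}, an agent is a point to be visited by a closed walk through a root. In \emph{metric facility location}, it is a client to be assigned to an open, uncapacitated facility. In each problem the union of two solutions is a solution, so all of them are subadditive.

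\begin{corollary}\label{cor}
For every constant $\eps>0$, each problem below has a weakly group-strategyproof polynomial-time mechanism that is $(\alpha+\eps)$-budget-balanced and $O(\log n)$-approximate.
\begin{center}\normalfont
\begin{tabular}{l|l|l}
Problem & $\alpha$ & $\rho$\\ \hline
Steiner tree & any constant above $\ln4$ \cite{BGRS13} & $2$ \cite{GW95}\\
Steiner forest & $2-10^{-11}$ \cite{AGHJM25} & $3$ \cite{HJ06}\\
Planar Steiner forest & any constant above $1$ \cite{BHM11} & $3$ \cite{HJ06}\\
Survivable network design & $2$ \cite{Jain01} & $O(1)$ \cite{HKKN12}\\
Metric TSP & $3/2$ \cite{Chr76} & $2$ \cite{GW95}\\
Metric facility location & $1.488$ \cite{Li13} & $3$ \cite{CKMN01}
\end{tabular}
\end{center}
\end{corollary}

\begin{proof}
The cited papers give polynomial-time algorithms with ratio $\alpha$ for the problem and ratio $\rho$ for its prize-collecting version. Apply Theorem~\ref{thm:main} with a sufficiently small constant parameter. Where a cited algorithm is used in randomized form, as for facility location, the guarantees hold in the sense of the following remark.
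\end{proof}

\begin{remark}\label{rem:random}
Suppose that $\alg$ has ratio $\alpha$ only in expectation. When a set is first queried, run $\alg$ on it $\lceil 2n/\log(1+\eps)\rceil$ times and store the best solution. We may regard the coins for all $2^n$ sets as fixed in advance. By Markov's inequality and a union bound, all answers are $(1+\eps)\alpha$-approximate with probability at least $1-2^{-n}$. On this event, Theorem~\ref{thm:main} holds for all bids with $(1+\eps)\alpha$ in place of $\alpha$. The proofs of the incentive guarantee, of cost recovery and of the running time do not use the approximation ratio, so these hold for every outcome of the coins.
\end{remark}

\section{Lower Bounds for Budget-Balanced Mechanisms}\label{sec:lb}

The social cost bound of Corollary~\ref{cor} is optimal up to a constant. Each problem there contains the excludable public good, in which every nonempty set costs $1$. Dobzinski et al.\ \cite{DMRS08} proved that every truthful cost-recovering mechanism for this good has approximation factor $\Omega(\log n)$, regardless of running time.

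The budget balance of Theorem~\ref{thm:main} is optimal up to the factor $1+\eps$, in the following sense.

\begin{proposition}
Consider a class of instances that is closed under deleting agents, and in which some solution for any set can be found in polynomial time. If the class has a polynomial-time mechanism that is $\beta$-budget-balanced and $r$-approximate, for a given bound $r$, then it has polynomial-time algorithms $\alg$ and $\pc$ with $\alpha=\beta$ and $\rho=r$.
\end{proposition}

\begin{proof}
For $\pc(R,q)$, delete the agents outside $R$ and run the mechanism with all bids equal to $q$. For $\alg(X)$, delete the agents outside $X$, find a solution of some cost $U$, and run the mechanism with all bids equal to $rU+1$. The social cost is at most $rU$, so everyone is served. By budget balance, the solution costs at most $\beta C(X)$.
\end{proof}

Finally, the reductions of \cite{GS12,FLSS13} recover costs for every monotone cost function. No such generality is possible once overcharging is limited.

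\begin{example}\label{ex}
There are two agents, with $C(\{1\})=C(\{2\})=0$ and $C(\{1,2\})=1$.
\end{example}

\begin{proposition}
For all finite $\beta,r\ge1$, no deterministic truthful mechanism for Example~\ref{ex} is both $\beta$-budget-balanced and $r$-approximate.
\end{proposition}

\begin{proof}
Let $\delta=1/(2r)$. The profiles $(\delta,\delta)$, $(1,\delta)$ and $(\delta,1)$ all have $\OPT\le\delta$, so the mechanism has social cost at most $1/2$ on each. On $(\delta,\delta)$ some agent is therefore unserved, say agent $1$. On $(1,\delta)$ the mechanism must serve exactly agent $1$, and budget balance forces the price to be $0$. So on $(\delta,\delta)$, agent $1$ gains by bidding $1$.
\end{proof}

\appendix
\section{Proof of Lemma~\ref{lem:wgsp}}\label{app}

Fix a coalition and the bids of the agents outside it. Compare the run in which the coalition bids truthfully with a run in which it does not. In the truthful run, every member has nonnegative utility. If all offers receive the same answers in the two runs, the outcomes are the same and nobody gains.

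Otherwise, consider the first offer that is answered differently. It is the same offer $q$ in both runs, and it is made to a member $i$ of the coalition. If $q\le v_i$, then $i$ refuses it in the second run and has utility $0$. If $q>v_i$, then $i$ accepts it in the second run, and ends up either unserved or paying at least $q$. In both cases $i$ has utility at most $0$ in the second run, and so is not strictly better off. \qed

\end{document}
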